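\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbf G}
\newcommand{\Ex}{\mathbf E}
\newcommand{\X}{\mathbf X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\fs}{f^\#}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\OPN}{\operatorname{Op}_N}

\begin{document}

\title[Matrix elements without desymmetrization]
{On the distribution of matrix elements for the quantum cat map without desymmetrization}
\author{Claude}
\date{Autonomous unpublished manuscript}

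\begin{abstract}
Kurlberg and Rudnick computed the second and fourth moments of the normalized matrix elements of the quantum cat map in a Hecke basis, and conjectured their limit law. We remove the Hecke hypothesis. At every prime level we compute all moments for a random eigenbasis, with an optimal error term. The law depends on the spectral multiplicity $d$: it is the conjectured one for $d=1$ and becomes Gaussian as $d\to\infty$. We also determine the limit laws of arbitrary eigenbases. The proofs rest on a joint Sato--Tate law for all matrix elements between Hecke eigenfunctions, diagonal and off-diagonal, at both split and inert primes.
\end{abstract}

\maketitle

\section{Introduction}

When the classical dynamics is chaotic, the diagonal matrix elements of an observable in a quantum eigenbasis cluster around its phase space average. The deviations are predicted to be Gaussian, with a variance determined by the classical correlations \cite{FP,EFK}. Kurlberg and Rudnick \cite{KR} found that the quantum cat map violates this prediction once it is desymmetrized, that is, once the basis is required to diagonalize the Hecke operators. But whenever the spectrum is degenerate, the Hecke basis is only one eigenbasis among many. In this paper we find the distribution of the matrix elements in the others.

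We fix notation, leaving details to Section~\ref{sec:back}. Let $A\in SL_2(\Z)$ be hyperbolic, with $A\equiv I\bmod 2$. Put $\omega(m,n)=m_1n_2-m_2n_1$. The quadratic form $Q(n)=\omega(n,nA)$ has discriminant $D=(\tr A)^2-4$. The inverse Planck constant is a prime $N\ge5$ not dividing $D$, and we write $\F=\Z/N\Z$ and $\epsilon=(\frac DN)$. The centralizer $C$ of $A$ in $SL_2(\F)$ has order $N-\epsilon$. It acts on $L^2(\F)$ by the Hecke operators $U(B)$, and up to a phase $U(A)$ is the quantum cat map. We fix a real observable $f\in C^\infty(\R^2/\Z^2)$, of mean zero without loss of generality. Its normalized matrix elements in an orthonormal basis $\{\phi_j\}$ are
$$F_j=\sqrt N\,\langle\OPN(f)\phi_j,\phi_j\rangle .$$

For a Hecke basis, it was conjectured in \cite{KR} that the limit law of the $F_j$ is that of
\begin{equation}\label{KRlaw}
\sum_{\nu\ne0}\fs(\nu)\tr g_\nu,\qquad \fs(\nu)=\sum_{Q(n)=\nu}(-1)^{n_1n_2}\widehat f(n),
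\end{equation}
with independent Haar distributed $g_\nu\in SU(2)$. The main theorems of \cite{KR} verify the second and fourth moments. Gurevich and Hadani \cite{GH} proved that these $F_j$ are bounded, and Rosenzweig \cite{Ro} treated the fifth moment. At split primes each Fourier mode gives a character sum, whose Sato--Tate law was proved by Katz \cite[Ch.~14]{Ka}. All of this concerns diagonal elements in the Hecke basis.

Let $H$ be any subgroup of $C$ containing $A$, and let $d=[C:H]$. An \emph{$H$-basis} is an orthonormal basis of joint eigenvectors of the $U(B)$, $B\in H$. For $H=C$ it is a Hecke basis, and for $H=\langle A\rangle$ it is an \emph{arbitrary eigenbasis} of the cat map. All but one of the joint eigenspaces have dimension $d$. A \emph{random} $H$-basis is chosen according to Haar measure, independently in each eigenspace.

The answer involves a $d\times d$ random matrix. Fix a reflection $R$ in the orthogonal group of $Q$ over $\F$. For each character $\rho$ of $C$ choose a function $\eta_\rho$ of modulus one on $\{n\in\F^2:Q(n)\ne0\}$ such that
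\begin{equation}\label{eta}
\eta_\rho(nB)=\rho(B)\eta_\rho(n)\quad(B\in C),\qquad \eta_\rho(nR)=\overline{\eta_\rho(n)},
\end{equation}
taking $\eta_1=1$. It is unique up to a sign on each conic $Q=\nu$. For $\nu\in\F^*$ set
$$\fs(\nu,\rho)=\sum_{n\in\Z^2:\ Q(n)\equiv\nu}(-1)^{n_1n_2}\eta_\rho(n)\widehat f(n).$$
Let $\Gamma=\{\rho_1,\dots,\rho_d\}$ be the group of characters of $C/H$, and let $\X$ be the Hermitian matrix with entries
$$\X_{ij}=\sum_{\nu\in\F^*}\fs(\nu,\rho_j\bar\rho_i)\tr g_{\nu,i,j}\qquad(i\le j),$$
where the $g_{\nu,i,j}\in SU(2)$ are independent and Haar distributed. Finally, let $Z=\langle\X v,v\rangle$, with $v$ an independent uniformly distributed unit vector in $\CC^d$.

\begin{thm}\label{thm:main}
For a random $H$-basis and every $k\ge1$,
\begin{equation}\label{main}
\Ex\ \frac1N\sum_{j=1}^NF_j^k=\Ex Z^k+O(N^{-1/2}).
\end{equation}
The implied constant depends only on $A$, $f$ and $k$, and the exponent $1/2$ cannot be increased. Moreover, if one subgroup $H$ is chosen for each prime $N$, then almost surely $\frac1N\sum_jw(F_j)-\Ex\, w(Z)\to0$ for all bounded continuous $w$.
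\end{thm}

Nothing is assumed about the order of $A$ or the splitting of $N$. The case $d=1$ gives the law \eqref{KRlaw}. To describe the dependence on $d$, put
$$\sigma_H^2=\sum_{\Omega}\Big|\sum_{n\bmod N\in \Omega}(-1)^{n_1n_2}\widehat f(n)\Big|^2,$$
where $\Omega$ runs over the $H$-orbits in $\{Q\neq0\}\subset\F^2$.

\begin{cor}\label{cor:gauss}
For a random $H$-basis,
$$\Ex\ \frac1N\sum_jF_j^2=\frac{\sigma_C^2+d\,\sigma_H^2}{d+1}+O(N^{-1/2}).$$
Along any sequence of primes with $d\to\infty$ and $\sigma_H\to\sigma$, the limit law of the $F_j$ is almost surely the centered Gaussian of variance $\sigma^2$.
\end{cor}

The study of random eigenbases goes back to Zelditch \cite{Ze}. A Gaussian law of this kind was proved by Shou \cite{Sh} for the Walsh-quantized baker's map.

We next consider all bases. Given a sequence of primes $N\to\infty$ and subgroups $H$, call a probability measure \emph{attainable} if it is the limit law of the $F_j$ for some sequence of $H$-bases. For $\lambda\in\R^d$ let $\mathcal P(\lambda)$ be the convex hull of the permutations of $\lambda$.

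\begin{thm}\label{thm:all}
\textup{(a)} Suppose that $d$ is constant and that the vector of ordered eigenvalues of $\X$ converges in law to $\Lambda$, as it does along a subsequence. Then the attainable measures are exactly those of the form $\frac1d\sum_i\operatorname{law}(b_i)$, where $b$ is a random vector coupled to $\Lambda$ so that $b\in\mathcal P(\Lambda)$.

\textup{(b)} If $d\to\infty$ and $\liminf\sigma_H>0$, then every probability measure on $\R$ is attainable.
\end{thm}

Both theorems require the off-diagonal matrix elements. We label the Hecke eigenfunctions $\psi_\chi$ by the nontrivial characters of $C$ and put $\psi_1=0$. In Section~\ref{sec:real} we normalize each $\psi_\chi$, up to sign, so that
\begin{equation}\label{defV}
\sqrt N\,\langle W(n)\psi_{\chi'},\psi_\chi\rangle=\eta_{\chi'\bar\chi}(n)\,V_{Q(n)}(\chi,\chi')\qquad(Q(n)\neq0)
\end{equation}
with $V_\nu(\chi,\chi')$ real. Here $W(n)$ is the phase space translation by $n\in\F^2$. Write $\Ex_\pm$ for the average over all choices of the signs of the $\psi_\chi$.

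\begin{thm}\label{thm:joint}
For $1\le i\le s$ let $\nu_i\in\F^*$ and let $\rho_i,\rho_i'$ be characters of $C$, possibly equal. Assume that the pairs $(\nu_i,\{\rho_i,\rho_i'\})$ are distinct. Then for positive integers $k_i$ with sum $k$,
$$\frac1{|C|}\sum_{\chi}\Ex_\pm\prod_{i=1}^sV_{\nu_i}(\chi\rho_i,\chi\rho_i')^{k_i}
=\prod_{i=1}^s\int_{SU(2)}(\tr g)^{k_i}dg+O(N^{-1/2}).$$
The implied constant depends only on $k$.
\end{thm}

The proof uses Katz's theory of Mellin transforms \cite{Ka}, and the diagonal case at split primes is close to his examples. The theory was extended to general commutative groups in \cite{FFK}. The main new work concerns off-diagonal elements at inert primes. There we express products of matrix elements along closed walks, rather than individual elements, as Mellin transforms.

The uniformity in Theorem~\ref{thm:joint} has two further consequences. Let $P(\theta)$ be the sum of $\langle\OPN(f)\phi_j,\phi_j\rangle$ over the eigenfunctions of $U(A)$ with eigenphase in $[\theta,\theta+1/L)\subset\R/\Z$. Its variance was found in \cite{KRR}. Rosenzweig \cite{Ro} bounded its third moment and conjectured, from the expected independence of the diagonal elements, that it is asymptotically Gaussian.

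\begin{thm}\label{thm:window}
\textup{(a)} If $L=N^{1-o(1)}$ and $L=o(\ord(A\bmod N))$, then for uniformly distributed $\theta$, $\sqrt L\,P(\theta)$ converges in law to the centered Gaussian of variance $\sum_{\nu\ne0}\fs(\nu)^2$.

\textup{(b)} If $d\to\infty$, $d=N^{o(1)}$ and $\sigma_H\to\sigma$, then the eigenvalue distribution of $|H|^{-1/2}\sum_{B\in H}U(B)^{-1}\OPN(f)U(B)$ tends to the semicircle law of variance $\sigma^2$.
\end{thm}

\section{Background}\label{sec:back}

\subsection{Quantization}
We use the quantization of \cite{KR0,KR}. Write $e(t)=e^{2\pi it}$, and $e_N(t)=e(t/N)$ for $t\in\F$. For $n\in\F^2$ let
$$(W(n)\phi)(y)=e_N\big(n_2(y+n_1/2)\big)\,\phi(y+n_1).$$
This is $(-1)^{n_1n_2}T_N(n)$ in the notation of \cite{KR}, so that
$$\OPN(f)=\sum_{n\in\Z^2}(-1)^{n_1n_2}\widehat f(n)W(n).$$
The $W(n)$ form an orthogonal basis of the operators on $L^2(\F)$, and $\tr W(n)=0$ for $n\ne0$. The Hecke operators form a unitary representation of $C$, and
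\begin{equation}\label{rules}
\begin{gathered}
W(m)W(n)=e_N(\omega(m,n)/2)\,W(m+n),\\
U(B)^{-1}W(n)U(B)=W(nB).
\end{gathered}
\end{equation}
The group $C=SO(Q,\F)$ acts simply transitively on each conic $Q=\nu\ne0$. For $B\ne1$ in $C$ the matrix $B-1$ is invertible, and we put
$$q(n,B)=\tfrac12\,\omega\big(n,n(B-1)^{-1}\big).$$

\subsection{Hecke eigenfunctions}
The following trace formula is known; see \cite{KRR,Ro}.

\begin{lem}\label{lem:trace}
After twisting $U$ by a character, each nontrivial character of $C$ occurs once in $U$, the trivial one occurs $1+\epsilon$ times, and
$$\tr(W(n)U(B))=\epsilon\, e_N(q(n,B))\qquad(B\ne1).$$
\end{lem}
\begin{proof}
Write $n=w(B-1)$. By \eqref{rules},
$$W(wB)U(B)W(-wB)=e_N(-q(n,B))\,W(n)U(B),$$
so $\tr(W(n)U(B))=e_N(q(n,B))\tr U(B)$. Parseval's identity in the basis $W(n)$ now gives $|\tr U(B)|=1$. Hence the multiplicities satisfy $\sum m_\chi=N$ and $\sum m_\chi^2=(N^2+|C|-1)/|C|=N+\epsilon+1$. Thus $\sum(m_\chi-1)^2=1$ and $\sum(m_\chi-1)=\epsilon$. We twist so that the one character with $m_\chi\ne1$ is trivial. Then $\tr U(B)=\epsilon$ for $B\neq1$.
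\end{proof}

We keep this normalization, and write $\Pi_\chi=|C|^{-1}\sum_B\bar\chi(B)U(B)$ for the projection onto the $\chi$-eigenspace.

\subsection{A real normalization}\label{sec:real}
We have $\det R=-1$ and $BR=RB^{-1}$ for $B\in C$. If $Q(n_0)\ne0$ and $n_0R=n_0B_0$, then the solutions of \eqref{eta} on the conic through $n_0$ are $\eta_\rho(n_0B)=\pm\rho(B_0)^{-1/2}\rho(B)$.

By the Stone--von Neumann theorem there is an antiunitary $J$ with $JW(n)J^{-1}=W(nR)$. By \eqref{rules}, $JU(B)J^{-1}$ is a scalar multiple of $U(B^{-1})$, and comparing traces shows that they are equal. So $J$ preserves each $\chi$-eigenspace. For $\chi\ne1$ we let $\psi_\chi$ be one of the two unit vectors in that eigenspace which are fixed by $J$.

Denote the left side of \eqref{defV} by $M_n(\chi,\chi')$. Then $M_{nB}=\chi'\bar\chi(B)M_n$ and $M_{nR}=\overline{M_n}$. Therefore $M_n/\eta_{\chi'\bar\chi}(n)$ is constant on each conic and real, which proves \eqref{defV}. Taking adjoints, we get for $Q(n)=\nu$
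\begin{equation}\label{reverse}
V_\nu(\chi\rho,\chi\rho')=\overline{\eta_{\rho'\bar\rho}(n)}\,M_n(\chi\rho,\chi\rho')=\eta_{\rho'\bar\rho}(n)\,M_{-n}(\chi\rho',\chi\rho).
\end{equation}

\subsection{Sheaves on the Hecke torus}\label{sec:sheaves}
Let $\G$ be the centralizer of $A$ in the algebraic group $SL_2$ over $\F$, so that $C=\G(\F)$. Over the quadratic extension $\F'$ of $\F$ we choose coordinates $n=(a,b)$ in which $\omega(n,n')=ab'-a'b$ and $B\in\G$ acts by $(a,b)\mapsto(ax,b/x)$. The coordinate $x$ identifies $\G$ with $\G_m$ over $\F'$, and
\begin{equation}\label{coords}
ab=\kappa Q(n)\ \text{ with }\kappa^2=1/D,\qquad q(n,B)=\frac{ab}2\,\frac{1+x}{1-x}.
\end{equation}

We use $\ell$-adic complexes and perverse sheaves as in \cite{BBD}, with $\ell\ne N$ and $\overline{\mathbf Q}_\ell$ identified with $\CC$. ``Geometric'' means over $\overline\F$. The \emph{constituents} of a complex are the simple subquotients of its perverse cohomology sheaves, counted with multiplicity.

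Let $\cL(h)$ be the Artin--Schreier sheaf with trace function $e_N(h)$, and $\cL_\chi$ the Lang sheaf on $\G$ with trace function $\bar\chi$. Over $\F'$ the $\cL_\chi$ are Kummer sheaves, and they are geometrically pairwise non-isomorphic. A complex $K$ on $\G$ with trace function $t_K$ has the Mellin transform
$$S(K,\chi)=\sum_{B\in C}t_K(B)\bar\chi(B).$$
If $m$ denotes multiplication and $K*K'=Rm_!(K\boxtimes K')$, then $S(K*K',\chi)=S(K,\chi)S(K',\chi)$.

We need three facts, due to Gabber--Loeser \cite{GL} and Katz \cite[Chs.~2--4 and Cor.~8.3]{Ka}. They are applied only over $\F'$ or $\overline\F$.
\begin{enumerate}
\item[(K1)] A simple perverse sheaf $P$ on $\G_m/\overline\F$ is either punctual, of the form $\delta_x$, or a middle extension $j_*\cF[1]$. Its Euler characteristic $\dim P$ is $1$ in the first case. In the second it is the sum of all Swan conductors of $\cF$ and of the drops in rank on $\G_m$. It vanishes exactly when $P$ is a shifted Kummer sheaf. Such $P$, and complexes with only such constituents, are called \emph{negligible}.
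\item[(K2)] A convolution with a negligible factor is negligible. Modulo negligible objects, convolution preserves perversity and purity of weight $0$. It makes the geometric perverse sheaves, modulo negligible ones, a neutral Tannakian category. The unit is $\delta_1$, the dimension is the Euler characteristic, and the dual is the Verdier dual pulled back by $x\mapsto1/x$.
\item[(K3)] Let $P$ be geometrically simple, non-negligible and pure of weight $0$. If $P$ is not geometrically isomorphic to a nontrivial multiplicative translate of itself, then the identity component of its geometric Tannakian group acts irreducibly.
\end{enumerate}

Until the end of Section~\ref{sec:joint}, all bounds depend only on the integer $k$ of Theorem~\ref{thm:joint}. The \emph{size} of a complex is the sum of the generic ranks and the Euler characteristics of its geometric constituents. A complex on $\G/\F$ is \emph{admissible} if its size is bounded and its non-negligible constituents lie in perverse degree $0$ and are pure of weight $0$. This can be checked over $\F'$.

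\begin{lem}\label{lem:adm}
\textup{(i)} The size of $K*K'$ is bounded in terms of the sizes of $K$ and $K'$. If both are admissible, so is $K*K'$.

\textup{(ii)} If $K$ is admissible, then $S(K,\chi)=\sum_PS(P,\chi)$ for all but $O(1)$ characters, where $P$ runs over the non-negligible constituents of $K$ over $\F$.

\textup{(iii)} Suppose in addition that $K$ has no punctual constituent. If $\Phi(\chi)$ is bounded and equals $S(K,\chi)$ for all but $O(1)$ characters, then $|C|^{-1}\sum_\chi\Phi(\chi)\ll N^{-1/2}$.
\end{lem}
\begin{proof}
(i) It suffices to bound the size of $P*P'$ for simple non-punctual $P,P'$, of generic ranks $r,r'$. By (K2) the Euler characteristics of the constituents add up to $\dim P\dim P'$. Their ranks add up to the total dimension of a generic stalk. That stalk is the cohomology of a tensor product of two sheaves on $\G_m$ with disjoint singularities. Here $H^0_c=0$ and $\dim H^2_c\le rr'$, and by the Grothendieck--Ogg--Shafarevich formula $\dim H^1_c-\dim H_c^2\le r'\dim P+r\dim P'$. This bounds the size, and the second assertion follows from (K2).

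(ii) If $P$ is negligible, then $P\otimes\cL_\chi$ has no cohomology unless $\cL_{\bar\chi}[1]$ is a geometric constituent of $P$. This excludes $O(1)$ characters.

(iii) Each $P$ in (ii) is $j_*\cF[1]$ with $\cF$ pure of weight $-1$. Hence $t=\sum_Pt_P$ is $O(N^{-1/2})$ at every point, including the singular ones \cite[1.8.1]{De}. The Mellin transform of $t$ has mean $t(1)$ and is everywhere $O(N^{1/2})$. It differs from $\Phi$ at $O(1)$ characters, which changes the mean by $O(N^{-1/2})$.
\end{proof}

\section{Products along closed walks}

\subsection{The trace sheaf}
The next lemma describes the restriction to $\G$ of the geometric Weil representation of Gurevich and Hadani \cite{GH2}, in our normalization. We give a direct proof.

\begin{lem}\label{lem:T}
There is a complex $\cT$ on $\mathbf A^2\times\G$ over $\F$ with trace function $\tr(W(n)U(B))$ such that, over $\F'$,
$$\cT\simeq R\pi_!\,\cL\big(b(y+a/2)\big).$$
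Here $\pi$ is the map forgetting $y$ on the variety $\{(a,b,x,y):y=x(y+a)\}$.
\end{lem}
\begin{proof}
Let $\cT[3]$ be the middle extension of $\cL(q)[3]$ from the open set $B\ne1$, with Frobenius multiplied by $\epsilon$.

Put $z=y+a/2$. Then $R\pi_!\cL(bz)[3]$ is the Fourier transform, in the variable $z$, of the constant perverse sheaf on the closed surface $z-a/2=x(z+a/2)$. This surface is isomorphic to $\G_m\times\mathbf A^1$ by $(x,z+a/2)$. The Fourier transform preserves simple perverse sheaves \cite[\S1.3]{La}, so $R\pi_!\cL(bz)[3]$ is simple. For $x\ne1$ we have $y=ax/(1-x)$, and $bz=q$ by \eqref{coords}. This proves the isomorphism.

By Lemma~\ref{lem:trace} the trace function is correct for $B\ne1$. At $B=1$ the isomorphism shows that the stalk vanishes for $n\ne0$, and is a line in degree $2$ for $n=0$. It remains to show that $t_\cT(0,1)=N$.

Consider the direct image of $\cT$ with compact supports on $\G\smallsetminus\{-1\}$. Integration over $b$ imposes $z=0$, and then $a=0$. So this direct image is a geometrically constant sheaf of rank one in degree $2$, and $\sum_nt_\cT(n,B)$ is independent of $B\ne-1$. For $B\ne\pm1$ the form $q(\cdot,B)$ is a nonzero multiple of $Q$, whose Gauss sum is $\epsilon N$. The constant is therefore $N$.
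\end{proof}

\subsection{Closed walks}
For $\lambda\in\F'^*$ let $E(\lambda,\rho,\rho')$ be the extension by zero, from $u\ne1$ to $\G_m/\F'$, of
$$\cL_\rho(u)\otimes\cL_{\rho'\bar\rho}(1-u)\otimes\cL\Big(\frac\lambda2\,\frac{1+u}{1-u}\Big)[1](1/2).$$
The underlying sheaf has rank one, is tame at $0$ and $\infty$, and has Swan conductor $1$ at $u=1$. So $E$ is geometrically simple, pure of weight $0$ and of dimension $2$. Substituting $1/u$ for $u$ in the dual sheaf shows that, geometrically,
\begin{equation}\label{dual}
E(\lambda,\rho,\rho')^\vee\simeq E(\lambda,\rho',\rho).
\end{equation}
The only singularity of $E$ in $\G_m$ is $1$, so (K3) applies. Hence the geometric Tannakian group of $E$ contains $SL_2$, and $E\otimes E^\vee=\delta_1\oplus\Ad E$ with $\Ad E$ irreducible of dimension $3$.

\begin{prop}\label{prop:walk}
Let $n_1,\dots,n_l\in\F^2$ satisfy $Q(n_i)\ne0$, with $l$ bounded, and let $\rho_0,\dots,\rho_l$ be characters with $\rho_l=\rho_0$. There is an admissible complex $K$ on $\G/\F$ such that for all $\chi$
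\begin{equation}\label{walk}
S(K,\chi)=\Big(\frac{-|C|}{\sqrt N}\Big)^l\tr\big(W(n_1)\Pi_{\chi\rho_1}\cdots W(n_l)\Pi_{\chi\rho_l}\big).
\end{equation}
Geometrically, and modulo negligible objects, $K$ is the convolution of the $E_i=E(\kappa Q(n_i),\rho_{i-1},\rho_i)$.
\end{prop}

If no $\chi\rho_i$ is trivial, the right side of \eqref{walk} equals
\begin{equation}\label{walk2}
(-|C|/N)^l\prod_{i=1}^lM_{n_i}(\chi\rho_{i-1},\chi\rho_i).
\end{equation}

\begin{proof}
On $\G^l$ define the regular maps $m=B_1\cdots B_l$ and
$$n_i'=n_i(B_1\cdots B_{i-1})^{-1},\qquad n'=\sum_in_i',\qquad h=\frac12\sum_{i<j}\omega(n_i',n_j').$$
By \eqref{rules}, $W(n_1)U(B_1)\cdots W(n_l)U(B_l)=e_N(h)W(n')U(m)$. Hence \eqref{walk} holds for
$$K=Rm_!\Big(\cL(h)\otimes(n',m)^*\cT\otimes\bigotimes_i\cL_{\rho_i}(B_i)\Big)[l](l/2).$$

Now work over $\F'$ and insert Lemma~\ref{lem:T}. Write $n_i=(a_i,b_i)$, $n_i'=(a_i',b_i')$ and $n'=(a',b')$, and put $y_i=x_1\cdots x_i(y+a_1'+\dots+a_i')$. Then
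$$h+b'\Big(y+\frac{a'}2\Big)=b'y+\sum_{j<i}a_j'b_i'+\frac12\sum_ia_i'b_i'=\sum_ib_i\Big(y_{i-1}+\frac{a_i}2\Big).$$
By base change, $K[-l](-l/2)$ is therefore the direct image with compact supports, under $m=\prod x_i$, of the sheaf
\begin{equation}\label{onY}
\bigotimes_i\cL_{\rho_i}(x_i)\otimes\cL\big(b_i(y_{i-1}+a_i/2)\big)
\end{equation}
on the variety $\{y_i=x_i(y_{i-1}+a_i),\ i\in\Z/l\Z\}$. We stratify this variety by the set $I=\{i:y_i=0\}$. Note that every $a_i$ is nonzero.

On the open stratum $I=\emptyset$ we have $x_i=y_i/(y_{i-1}+a_i)$. The functions $u_i=y_{i-1}/(y_{i-1}+a_i)$ identify the stratum with $(\G_m\smallsetminus\{1\})^l$, and $m=\prod u_i$. Moreover
$$y_{i-1}=\frac{a_iu_i}{1-u_i},\qquad y_{i-1}+a_i=\frac{a_i}{1-u_i}.$$
The factors of \eqref{onY} involving $y_{i-1}$ are
$$\cL_{\rho_{i-1}}(y_{i-1})\otimes\cL_{\bar\rho_i}(y_{i-1}+a_i)\otimes\cL\big(b_i(y_{i-1}+a_i/2)\big).$$
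Up to a constant twist of modulus one, this is the sheaf defining $E_i$. So the open stratum contributes such a twist of $E_1*\dots*E_l$.

On a nonempty stratum with $I\ne\emptyset$, the variable $x_i$ is free for $i\in I$ and is given by the same formula for $i\notin I$. The variable $y_{i-1}$ is constant if $i-1\in I$ or $i\in I$, and is otherwise parametrized by $u_i$. Up to shift, twist and translation, the stratum thus contributes the convolution of the $\cL_{\rho_i}$ with $i\in I$ and the $E_i$ with $i-1,i\notin I$. This is negligible. There are at most $2^l$ strata, so Lemma~\ref{lem:adm}(i) and (K2) show that $K$ is admissible.
\end{proof}

\subsection{Walks of length two}

\begin{lem}\label{lem:Ad}
Let $Q(n)\ne0$, $\lambda=\kappa Q(n)$ and $E=E(\lambda,\rho,\rho')$. There is an admissible, geometrically simple perverse sheaf $\cA$ on $\G/\F$, geometrically isomorphic to $\Ad E$, such that for all $\chi$
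\begin{equation}\label{HS}
1+S(\cA,\chi)=\frac{|C|^2}N\,\|\Pi_{\chi\rho}W(n)\Pi_{\chi\rho'}\|_{HS}^2\in[0,4].
\end{equation}
The geometric isomorphism class of $\Ad E$ determines $\lambda$ and $\{\rho,\rho'\}$.
\end{lem}

In particular all $V_\nu(\chi,\chi')$ are bounded, as is known from \cite{GH,GHS}.

\begin{proof}
Let $K$ be the complex of Proposition~\ref{prop:walk} for the vectors $n,-n$ and the characters $\rho,\rho',\rho$. On the fibre $m=1$, the vector $n'=n-nB_1^{-1}$ vanishes only at $B_1=1$. So the stalk of $K$ at $1$ is a line in degree $0$, with trace $1$. Let $\cA$ be the extension by zero of the restriction of $K$ to $\G\smallsetminus\{1\}$. The equality in \eqref{HS} is then \eqref{walk}. By \eqref{dual}, the only non-negligible geometric constituent of $\cA$ is $\Ad E$.

For $u=x_1x_2\ne1$ we can solve for
$$y_0=a\,\frac{u-x_2}{1-u},\qquad y_1=a\,\frac{x_1-u}{1-u},$$
and the phase in \eqref{onY} becomes $\lambda(1+u-x_1-x_2)/(1-u)$. Substituting $z_i=\lambda x_i/(u-1)$, we find that geometrically $\cA=j_!\cF[1]$, where
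$$\cF=\cL\Big(\lambda\frac{1+u}{1-u}\Big)\otimes\cL_{\rho\rho'}(u-1)\otimes\mathrm{Kl}\Big(\frac{\lambda^2u}{(u-1)^2}\Big).$$
Here $\mathrm{Kl}$ is the Kloosterman sheaf attached to $\cL_\rho$ and $\cL_{\rho'}$. By \cite[4.1.1, 7.4.1, 10.4.5]{GKM} it is lisse of rank $2$ on $\G_m$ and tame at $0$, where its local characters are $\cL_\rho,\cL_{\rho'}$. After pullback by $t\mapsto t^2$, its wild inertia at $\infty$ acts as on $\cL(2t)\oplus\cL(-2t)$.

Thus $\cF$ is lisse on $\G_m\smallsetminus\{1\}$, and its local characters at $0$ are $\cL_\rho,\cL_{\rho'}$. Near $u=1$ we take $t=\lambda\sqrt u/(u-1)$ and see that wild inertia acts on $\cF$ as on $\mathbf 1\oplus\cL(4\lambda/(1-u))$. So $\cF$ determines $\{\rho,\rho'\}$ and $\lambda$.

For each irreducible subquotient $\cF'$ of $\cF$, the Euler characteristic of $j_!\cF'[1]$ is at least the rank of $\cF'$. As $\cA$ has only one non-negligible constituent, $\cF$ is irreducible and $\cA=j_*\cF[1]$ is geometrically simple. It is pure of weight $0$, being a constituent of $K$. Finally, the cohomology of $\cA\otimes\cL_\chi$ is concentrated in degree $0$ and has dimension $3$. Deligne's theorem \cite[3.3.1]{De} gives $|S(\cA,\chi)|\le3$.
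\end{proof}

\section{Proof of Theorem~\ref{thm:joint}}\label{sec:joint}

Put $E_i=E(\kappa\nu_i,\rho_i,\rho_i')$ and $\Phi(\chi)=\prod_iV_{\nu_i}(\chi\rho_i,\chi\rho_i')^{k_i}$. Since $\Phi$ is bounded, we may assume that $N$ is large. The proof has three steps:
\begin{enumerate}
\item Show that the $E_i$ are geometrically independent.
\item Deduce cancellation when some $k_i$ is odd.
\item When all $k_i$ are even, use positivity to find the action of Frobenius over $\F$, and with it the main term.
\end{enumerate}

\subsection{Independence}

\begin{lem}\label{lem:group}
The geometric Tannakian group $\mathcal G$ of $E_1\oplus\dots\oplus E_s$ contains $\prod_iSL(E_i)$.
\end{lem}
\begin{proof}
We use Goursat's argument; compare \cite[Ch.~13]{Ka}. The group $\mathcal G$ is reductive. Its derived Lie algebra $\mathfrak g$ embeds in $\bigoplus\mathfrak{sl}(E_i)$ and maps onto each summand. If $\mathfrak k_i$ is the kernel of the $i$-th projection, then $\mathfrak g/\mathfrak k_i\simeq\Ad E_i$ as representations of $\mathcal G$. These are pairwise non-isomorphic by Lemma~\ref{lem:Ad}. So the $\mathfrak k_i$ are distinct maximal ideals of the semisimple algebra $\mathfrak g$, and $\mathfrak g=\bigoplus\mathfrak{sl}(E_i)$.
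\end{proof}

\subsection{Odd exponents}
Suppose that $k_1$, say, is odd. Form the multigraph whose vertices are characters, with $k_i$ edges joining $\rho_i$ to $\rho_i'$ for each $i$. A loop adds $2$ to the degree. If some vertex $\rho$ has odd degree, then $\Phi(\chi)$ changes sign with $\psi_{\chi\rho}$, so $\Ex_\pm\Phi(\chi)=0$.

Otherwise $\Phi$ does not depend on the signs, and the edges can be partitioned into closed walks. Let $K$ be the convolution of the complexes which Proposition~\ref{prop:walk} attaches to these walks. By \eqref{reverse} and \eqref{walk2}, $\Phi(\chi)=c\,S(K,\chi)$ for all but $O(1)$ characters, where $c$ is independent of $\chi$ and $|c|=(N/|C|)^k$.

By \eqref{dual}, $K$ is a tensor product in the Tannakian category, with $k_i$ factors equal to $E_i$ or $E_i^\vee$ for each $i$. The element $-1$ of $SL(E_1)\subset\mathcal G$ acts on it as $-1$. Since $SL_2$ has no nontrivial character, there is no one-dimensional subquotient. So $K$ has no punctual constituent, and Lemma~\ref{lem:adm}(iii) shows that the mean of $\Phi$ is $O(N^{-1/2})$. The main term of the theorem also vanishes in this case.

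\subsection{Even exponents}
Fix $i$ and omit it from the notation. Let $\cA$ be as in Lemma~\ref{lem:Ad}, and put $Y=1+S(\cA,\chi)\in[0,4]$. Outside $O(1)$ characters, $Y=(|C|/N)^2V_\nu(\chi\rho,\chi\rho')^2$.

We construct admissible, geometrically simple perverse sheaves $\cA_j$ over $\F$, for $j\le k+1$, which are geometrically $\operatorname{Sym}^{2j}E\otimes(\det E)^{-j}$. Start with $\cA_0=\delta_1$ and $\cA_1=\cA$. For $j\ge1$, the Clebsch--Gordan rule shows that $\cA*\cA_j$ has three non-negligible geometric constituents, of dimensions $2j+3$, $2j+1$ and $2j-1$. Frobenius cannot permute them, so each comes from a constituent over $\F$. We call the first one $\cA_{j+1}$. The other two are constant twists of $\cA_j$ and $\cA_{j-1}$, and by purity the constants have modulus one. With $a_j=S(\cA_j,\chi)$, Lemma~\ref{lem:adm}(ii) gives
\begin{equation}\label{rec}
a_1a_j=a_{j+1}+\beta_ja_j+\gamma_ja_{j-1},\qquad|\beta_j|=|\gamma_j|=1,
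\end{equation}
outside $O(1)$ characters.

Discard these characters for all $i$ and $j$, and let $\langle\cdot\rangle$ be the mean over the rest. There the $a_j$ are bounded, by \eqref{rec}. Write $\approx$ for equality up to $O(N^{-1/2})$. For $j\ne j'$ the convolution $\cA_j*\cA_{j'}$ has no one-dimensional constituent, so Lemma~\ref{lem:adm}(iii) gives
\begin{equation}\label{orth}
\langle a_ja_{j'}\rangle\approx0\qquad(j\ne j').
\end{equation}

Let $p_j$ be the real polynomial of degree $j$ with $p_j((\tr g)^2)=\tr\operatorname{Sym}^{2j}g$ on $SU(2)$. Then $p_0=1$, $p_1(Y)=Y-1$ and $p_1p_j=p_{j+1}+p_j+p_{j-1}$. We claim that
$$a_j\approx p_j(Y)\ \text{ pointwise},\qquad\langle a_j^2\rangle\approx1.$$
Both statements hold for $j=0$, and the first holds for $j=1$. Assume the first up to $j$ and the second up to $j-1$. Expanding $\langle a_1a_{j-1}a_j\rangle$ in two ways by \eqref{rec} and \eqref{orth} gives
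$$\langle a_j^2\rangle\approx\langle a_1a_{j-1}a_j\rangle\approx\gamma_j.$$
The left side is $\approx\langle p_j(Y)^2\rangle\ge0$ and $|\gamma_j|=1$, so all three quantities are $\approx1$. Next, $\langle Yp_j(Y)^2\rangle\approx1+\beta_j$. The left side is real, so $\beta_j\approx\pm1$. Since $Y\ge0$, the Cauchy--Schwarz inequality gives
$$1\approx\langle Yp_{j-1}(Y)p_j(Y)\rangle^2\le\langle Yp_{j-1}(Y)^2\rangle\,\langle Yp_j(Y)^2\rangle .$$
For large $N$ this rules out $\beta_j\approx-1$. Hence $\beta_j\approx\gamma_j\approx1$, and \eqref{rec} yields $a_{j+1}\approx p_{j+1}(Y)$. The claim follows.

Now restore the index $i$. If the $j_i$ are not all zero, then by Lemma~\ref{lem:group} the convolution of the $\cA_{i,j_i}$ is irreducible of dimension greater than one in the Tannakian category. Lemma~\ref{lem:adm}(iii) gives
$$\Big\langle\prod_ip_{j_i}(Y_i)\Big\rangle\approx\Big\langle\prod_ia_{i,j_i}\Big\rangle\approx0.$$
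Expand each $Y_i^{k_i/2}$ in the $p_j(Y_i)$. The coefficient of $p_0$ is $\int(\tr g)^{k_i}dg$, and the theorem follows. \qed

\section{Proof of Theorem~\ref{thm:main}}

From now on, implied constants may depend on $A$, $f$ and $k$.

\subsection{Reduction to blocks}
If $n\ne0$ and $N\mid Q(n)$, then $|n|\gg\sqrt N$. So, with an error in norm smaller than any power of $1/N$, we may replace $\sqrt N\OPN(f)$ by
$$\cO=\sqrt N\sum_{N\nmid Q(n)}(-1)^{n_1n_2}\widehat f(n)W(n).$$
We have $\|\cO\|\ll\sqrt N$. By \eqref{HS}, all entries of $\cO$ in a Hecke basis are $O(1)$, including those which involve the trivial character.

The joint eigenspaces of $H$ correspond to the $|H|$ cosets $\chi\Gamma$. For $\chi\notin\Gamma$, the compression of $\cO$ to the eigenspace is the Hermitian matrix
$$X(\chi)_{ij}=\langle\cO\psi_{\chi\rho_j},\psi_{\chi\rho_i}\rangle=\sum_\nu\fs(\nu,\rho_j\bar\rho_i)V_\nu(\chi\rho_i,\chi\rho_j).$$
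We define $X(\chi)$ by the same formula for $\chi\in\Gamma$. The true eigenspace for that coset, which we call \emph{exceptional}, has dimension $d+\epsilon$. This is $o(N)$, because $|H|\ge\ord(A\bmod N)\to\infty$.

For a permutation $\pi\in S_k$ put
$$\tr_\pi X=\sum_{i_1,\dots,i_k}\prod_{t=1}^kX_{i_ti_{\pi(t)}}.$$
This is the product of $\tr X^l$ over the cycle lengths $l$ of $\pi$.

\begin{prop}\label{prop:traces}
Uniformly in $H$,
\begin{equation}\label{traces}
\frac1{|C|}\sum_\chi\tr_\pi X(\chi)=\Ex\tr_\pi\X+O(d^kN^{-1/2}).
\end{equation}
Moreover, $d^{-k}\,\Ex\tr_\pi\X$ is $\sigma_H^k+O(1/d)$ if all cycles of $\pi$ have length $2$, and is $O(1/d)$ otherwise.
\end{prop}
\begin{proof}
The left side of \eqref{traces} does not depend on the signs of the $\psi_\chi$, so we may average over them. Write $\tr_\pi X(\chi)$ in terms of the entries with $i\le j$ and their conjugates. It becomes a polynomial in the $V_\nu(\chi\rho_i,\chi\rho_j)$, $i\le j$, and $\tr_\pi\X$ is the same polynomial in the $\tr g_{\nu,i,j}$. The absolute values of its coefficients add up to at most $d^k(\sum|\widehat f(n)|)^k$. Theorem~\ref{thm:joint} gives \eqref{traces}.

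Since $f$ is real, $|\fs(\nu,\rho)|=|\fs(\nu,\bar\rho)|$. Parseval's identity on $C/H$ then gives, for each $i$,
\begin{equation}\label{rows}
\sum_j\Ex|\X_{ij}|^2=\sum_{\rho\in\Gamma}\sum_\nu|\fs(\nu,\rho)|^2=d\,\sigma_H^2.
\end{equation}
The entries $\X_{ij}$ with $i\le j$ are independent, centered and bounded. In $\Ex\tr_\pi\X$, the tuples with a repeated index contribute $O(d^{k-1})$. A tuple of distinct indices contributes zero unless all cycles have length $2$. In that case these tuples contribute $(d^2\sigma_H^2)^{k/2}+O(d^{k-1})$ in total, by \eqref{rows}.
\end{proof}

\subsection{Moments}
For a uniform unit vector $v\in\CC^d$, the mean of $(vv^*)^{\otimes k}$ is the projection onto the symmetric tensors divided by its rank. Hence
\begin{equation}\label{sphere}
m_k(X):=\int\langle Xv,v\rangle^kdv=\frac{\sum_{\pi\in S_k}\tr_\pi X}{d(d+1)\cdots(d+k-1)}.
\end{equation}
If the entries of $X$ are at most $c$ in absolute value, then $|m_k(X)|\le k!\,c^k$.

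Each vector of a random $H$-basis is uniform on the unit sphere of its eigenspace. So the non-exceptional eigenspaces contribute $\sum_{\chi\notin\Gamma}m_k(X(\chi))$ to $\Ex\sum_jF_j^k$. The exceptional block $X'$ shares a principal submatrix of size $d-1$ with each $X(\chi)$, $\chi\in\Gamma$. Hence $\tr_\pi X'=\tr_\pi X(\chi)+O(d^{k-1})$, and this block contributes $\sum_{\chi\in\Gamma}m_k(X(\chi))+O(1)$. Altogether,
$$\Ex\ \frac1N\sum_jF_j^k=\frac1{|C|}\sum_\chi m_k(X(\chi))+O(1/N).$$
Now \eqref{traces} and \eqref{sphere} give \eqref{main}, since the factor $d^k$ in the error is absorbed by the denominator. The exponent is shown to be optimal in Section~\ref{sec:sharp}.

\subsection{Conclusion}
As $|\Ex Z^k|\le k!\,c^k$ with $c$ independent of $N$ and $k$, the laws of $Z$ are tight and each of their limit points is determined by its moments. Thus \eqref{main} implies that $\Ex\frac1N\sum_jw(F_j)-\Ex\,w(Z)\to0$ for bounded continuous $w$.

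For the almost sure statement we use \cite[Cor.~17]{MM}. It says that a function on a product of copies of the unitary group $U(d)$, with Lipschitz constant $c_0$ for the Hilbert--Schmidt metric, deviates from its mean by more than $t$ with probability at most $2\exp(-c_1dt^2/c_0^2)$. Here $c_1>0$ is absolute.

Let $w$ be bounded and $1$-Lipschitz. Apply this to $\frac1N\sum_jw(F_j)$, leaving out the $o(N)$ exceptional vectors. By Cauchy--Schwarz we may take
$$c_0=2N^{-1/2}\max_\chi\|X(\chi)\|\ll N^{-1/2}\min(d,\sqrt N),$$
so $d/c_0^2\gg\sqrt N$ for every $d$. The Borel--Cantelli lemma gives almost sure convergence for a countable convergence determining family of such $w$. Tightness extends it to all bounded continuous $w$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
We have $\Ex(\tr\X)^2=d\sigma_C^2$, and $\Ex\tr\X^2=d^2\sigma_H^2$ by \eqref{rows}. The variance formula follows from \eqref{sphere}. By Proposition~\ref{prop:traces} and \eqref{sphere}, $\Ex Z^k$ equals $\sigma_H^k$ times the number of pairings of $k$ points, up to $O(1/d)$. These are the Gaussian moments.
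\end{proof}

\section{Proofs of Theorems~\ref{thm:all} and~\ref{thm:window}}

The exceptional eigenspace does not affect limit laws, and we ignore it. By the Schur--Horn theorem \cite{Ho}, the diagonals of a Hermitian matrix with eigenvalue vector $\lambda$, taken over all orthonormal bases, are exactly the points of $\mathcal P(\lambda)$.

\subsection{Bounded multiplicity}
We prove Theorem~\ref{thm:all}(a). Let $\xi$ be a uniformly chosen eigenspace, and $\lambda_\xi$ the ordered eigenvalue vector of its block. These vectors lie in a fixed compact set, on which the power sums separate points. By \eqref{traces}, $\lambda_\xi\to\Lambda$ in law.

For any sequence of bases, the diagonals satisfy $b_\xi\in\mathcal P(\lambda_\xi)$. This is a closed condition. Passing to a subsequential limit of the pair $(\lambda_\xi,b_\xi)$ shows that every attainable measure has the stated form.

Conversely, given $(\Lambda,b)$, couple it with $\xi$ so that $\lambda_\xi-\Lambda\to0$ in probability. Let $b'$ be the point of $\mathcal P(\lambda_\xi)$ nearest to $b$. Then $|b'-b|\le|\lambda_\xi-\Lambda|$. Independently for each eigenspace, draw a diagonal from the conditional law of $b'$ given $\xi$, and realize it by a basis. The expected empirical measure tends to $\frac1d\sum_i\operatorname{law}(b_i)$. The empirical mean of a bounded test function has variance $O(1/|H|)\to0$. So some sequence of choices has the required limit.

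\subsection{Growing multiplicity}
We prove Theorem~\ref{thm:all}(b). Put $\tau_l=d^{-l}\tr X(\chi)^l$. By Proposition~\ref{prop:traces}, the means over $\chi$ of $\tau_1^2$, $(\tau_2-\sigma_H^2)^2$ and $\tau_4$ all tend to $0$. Outside a vanishing proportion of the blocks we therefore have, uniformly, $\tau_1=o(1)$, $\tau_2\gg1$ and $\tau_4=o(1)$. The eigenvalues of such a block satisfy $\frac1d\sum|\lambda_i|\ge\tau_2/\tau_4^{1/4}$, and so
$$\Delta:=\frac1{2d}\sum_i|\lambda_i-\tau_1|\to\infty .$$

The sum of the $m$ largest numbers $\lambda_i-\tau_1$ is concave in $m$, vanishes at $m=0$ and $m=d$, and has maximum $d\Delta$. It is thus at least $\min(m,d-m)\Delta$. If $b\in\R^d$ has sum zero and all $|b_i|\le\Delta$, then any $m$ of its entries add up to at most $\min(m,d-m)\Delta$. Hence $(b_i+\tau_1)_i$ is majorized by $\lambda$, that is, it lies in $\mathcal P(\lambda)$.

Compactly supported measures of mean zero are weakly dense among all probability measures, since a small distant atom can correct the mean. Given any probability measure $\mu$, a diagonal argument therefore provides vectors $b\in\R^d$ of sum zero whose empirical measures tend to $\mu$, with $\max|b_i|$ growing as slowly as we wish. We give each of the above blocks the diagonal $(b_i+\tau_1)_i$. This attains $\mu$. \qed

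\subsection{Short windows and time averages}
For Theorem~\ref{thm:window}(a), take $H=\langle A\rangle$ and $r=|H|$, and write $\chi(A)=e(\theta_\chi)$. A uniform $\theta$ can be written as $\theta_\chi+t$, with $\chi$ and $t\in[0,1/r)$ independent and uniform. The characters in the window are the $\chi\rho$ with $\rho$ in a set $\Sigma_t$ depending only on $t$, and
$$|\Sigma_t|=d\,(r/L+O(1))\sim N/L\to\infty .$$
With probability $1-O(1/L)$ the window misses the trivial character. Then, up to a negligible error,
$$\sqrt L\,P(\theta)=\sqrt{L/N}\sum_{\rho\in\Sigma_t}\sum_\nu\fs(\nu,1)V_\nu(\chi\rho,\chi\rho).$$
By Theorem~\ref{thm:joint}, the $k$-th moment of the right side differs by $O((N/L)^{k/2}N^{-1/2})=o(1)$ from that of $\sqrt{L/N}$ times a sum of $|\Sigma_t|$ independent copies of $\X_{11}$. These copies are bounded and centered, with variance $\sigma_C^2\to\sum\fs(\nu)^2$. So the moments tend to the Gaussian ones.

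In part (b), the operator acts on the eigenspace of $\chi\Gamma$ as $\sqrt{|H|/N}\,X(\chi)$, up to a negligible error, and $|H|/N\sim1/d$. By \eqref{traces}, the mean of $d^{-1-k/2}\tr X(\chi)^k$ is
$$d^{-1-k/2}\,\Ex\tr\X^k+O(d^{k/2}N^{-1/2}),$$
and the error tends to $0$. As in Wigner's proof, the only closed walks that survive in the limit are those going once around a tree with $k/2$ edges. Summing over the leaves successively and using \eqref{rows}, each rooted plane tree contributes $\sigma_H^k+o(1)$. This gives the moments of the semicircle law. \qed

\section{Discussion}

\subsection{The generic prediction}
Let $f$ be a trigonometric polynomial and $H=\langle A\rangle$. Suppose that $N$ is large and that distinct $A$-orbits meeting the support of $\widehat f$ remain distinct modulo $N$. Then, by the computation in \cite[\S6.1]{KR},
$$\sigma_H^2=\sum_{t\in\Z}\int f\cdot(f\circ A^t),$$
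which is the variance predicted in \cite{FP,EFK}. Corollary~\ref{cor:gauss} thus expresses the variance of a random eigenbasis as an average of the arithmetic and the generic variances, with weights $1$ and $d$. For bounded $d$ the variable $Z$ is bounded, so a nondegenerate Gaussian limit requires $d\to\infty$.

\subsection{The error term is optimal}\label{sec:sharp}
Take $H=C$ and $f(x)=\cos(2\pi n\cdot x)$, with $n\neq0$ and $\nu=Q(n)$. Then $\Ex Z^3=0$. The map $B\mapsto z=\kappa(1+x)/(1-x)$ is a bijection from $C\smallsetminus\{1\}$ onto $\{z\in\F:Dz^2\ne1\}$, and $q(n,B)=\nu z/2$. The relation $B_1B_2B_3=1$ becomes $z_1z_2+z_2z_3+z_3z_1=-1/D$. By Lemma~\ref{lem:trace} and orthogonality of characters,
$$\frac1N\sum_jF_j^3=\pm N^{-3/2}\sum_{z}e_N\big(\nu(z_1+z_2+z_3)/2\big)+O(1/N),$$
where $z$ runs over this quadric. We have included the points with some $z_i=\pm\kappa$. They form six lines, on each of which the sum vanishes, so they change the sum by $O(1)$.

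The section $z_1+z_2+z_3=s$ of the quadric is the conic $w_1^2+w_1w_2+w_2^2=s^2/3+1/D$. It has $N-(\frac{-3}N)$ points, plus $(\frac{-3}N)N$ when the right side vanishes. Therefore
$$\frac1N\sum_jF_j^3=\pm N^{-1/2}\sum_{Ds^2=-3}e_N(\nu s/2)+O(1/N).$$
For the infinitely many primes with $(\frac{-3D}N)=1$, the last sum has the form $2\cos\vartheta$, and replacing $n$ by $2n$ turns it into $2\cos4\vartheta$. Since $\max(|\cos\vartheta|,|\cos4\vartheta|)\ge1/4$, for one of these two observables the error in \eqref{main} is $\gg N^{-1/2}$ infinitely often.

\subsection{Longer windows}
Theorem~\ref{thm:window}(a) becomes false if $L=N^{1-o(1)}$ is weakened to $L\to\infty$. Harper \cite{Ha} found a similar failure for character sums over moving intervals.

Take $f$ as in Section~\ref{sec:sharp}. The Fourier coefficients of $\sqrt L\,P$ are
$$c_t=L^{-1/2}\,\tr\big(\OPN(f)U(A^t)\big)\int_0^1e(-ts/L)\,ds,$$
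and the traces have absolute value at most $1$. The rational numbers $q_t=q(n,A^t)$ converge exponentially fast as $t\to\pm\infty$. Given $L$, choose a very large prime $N$ congruent to $1$ modulo $2\det(A^t-1)$ for all $0<|t|\le L^2$. The order of $A$ modulo $N$ then exceeds $L^2$.

If $N\equiv1\bmod b$, then $e_N(a/b)=e(-a/b+a/(bN))$. So for $0<|t|\le L^2$ the trace is $\pm e(-q_t)+O(L^{-2})$, with a sign independent of $t$. The integral in $c_t$, and its derivative with respect to $t/L$, are $O((1+|t|/L)^{-1})$. It follows that
$$\int_0^1|1-e(\theta)|^2\,L\,P(\theta)^2d\theta=\sum_t|c_{t+1}-c_t|^2\ll1/L .$$
Thus $\sqrt L\,P\to0$ in measure, although $\sum\fs(\nu)^2=1$.

We do not know whether Theorem~\ref{thm:window} holds when $N/L$, or $d$, is a fixed power of $N$. We have also not treated composite $N$. For prime powers, already the Hecke basis has a different limit law \cite{Ke}.

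\end{document}
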